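\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,bm,esint}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\bm{A}}
\newcommand{\bE}{\bm{E}}
\newcommand{\bF}{\bm{F}}
\newcommand{\bG}{\bm{G}}
\newcommand{\bH}{\bm{H}}
\newcommand{\bU}{\bm{U}}
\newcommand{\bV}{\bm{V}}
\newcommand{\bW}{\bm{W}}
\newcommand{\bY}{\bm{Y}}
\newcommand{\bZ}{\bm{Z}}
\newcommand{\btau}{\bm{\tau}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
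\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sB}{\mathsf{B}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Xie's conjecture and unbounded Stokes flows]{Failure of Xie's conjecture and of the second order Caffarelli--Kohn--Nirenberg inequalities for solenoidal fields: unbounded Stokes flows in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the whole space, restricting to solenoidal fields improves the sharp constants of Hardy's inequality and of the Heisenberg Uncertainty Principle. In 1992 Xie conjectured an improvement of this kind for a second order inequality used in the theory of the Navier--Stokes equations, namely that $\|\bU\|_\infty^2\le\frac1{3\pi}\|\nabla\bU\|_2\|A_\Omega\bU\|_2$ on every domain $\Omega\subset\R^3$, where $A_\Omega$ is the Stokes operator. We prove that this is false, whatever the constant. We construct a bounded domain, smooth except at one boundary point, and a smooth compactly supported force for which the Stokes velocity belongs to no $L^q$ with $q>6$. The exponent $6$ is optimal. In the associated scale of second order Caffarelli--Kohn--Nirenberg inequalities, only the Sobolev and Hardy--Leray endpoints hold on all domains. The same singularity occurs for steady Navier--Stokes flows with small force and for the first Stokes eigenfunction. We also obtain unbounded solutions of the Lam\'e system for all Poisson ratios close to $\frac12$. In each case the singular point satisfies Wiener's criterion. The proof uses a flat dyadic tree, on which the Stokes pressure is an equilibrium charge density, and a shallow reservoir that conducts the pressure from its leaves to one small orifice.
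\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection{Solenoidal improvements of sharp inequalities}
The velocity of an incompressible fluid is solenoidal, and one may hope that the classical inequalities become stronger for such fields. Costin and Maz'ya \cite{CM08} confirmed this for the Hardy--Leray inequality under an assumption of axial symmetry, which Hamamoto \cite{Ham24} later removed: in $\R^3$,
\begin{equation}\label{HL}
\int_{\R^3}|\nabla\bU|^2dx\ \ge\ \frac{25}{68}\int_{\R^3}\frac{|\bU|^2}{|x|^2}dx\qquad\text{if }\dv\bU=0,
\end{equation}
in place of the scalar constant $\frac14$. Maz'ya \cite[Section 3.9]{Maz18} asked the same question for the Heisenberg Uncertainty Principle. It was answered by Cazacu, Flynn and Lam \cite{CFL22} in the plane and by Hamamoto \cite{Ham23} in higher dimensions. Do, Duong, Lam, Lu and Nguyen \cite{DDLLN1} then found the sharp stability of this inequality and of a family of second order Caffarelli--Kohn--Nirenberg (CKN) inequalities. They treated the second order uncertainty principle for solenoidal fields in \cite{DDLLN2}; see also \cite{CKN,DN26}.

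These results are set on the whole space, while fluids have walls. For first order inequalities such as \eqref{HL} the walls do no harm, since a field which vanishes on the boundary can be extended by zero. This argument is not available for second order inequalities. The present paper shows that for these the solenoidal constraint can destroy an inequality instead of improving it.

\subsection{Second order inequalities on domains and Xie's conjecture}
For scalar functions the basic result is the following.

\begin{theorema}[\cite{Xie91}]\label{TXie}
For every open set $\Omega\subset\R^3$ and every $u\in\dot H^1_0(\Omega)$ with $\Delta u\in L^2(\Omega)$,
\[
\|u\|_\infty^2\le\frac1{2\pi}\|\nabla u\|_2\|\Delta u\|_{L^2(\Omega)} .
\]
\end{theorema}

In hydrodynamics the Dirichlet Laplacian is replaced by the Stokes operator $A_\Omega$. On $\R^3$ the Fourier transform of a solenoidal field is orthogonal to $\xi$, and this multiplies the constant in Theorem \ref{TXie} by $\frac23$. Xie \cite{Xie92} conjectured that the resulting inequality
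\begin{equation}\label{Xie}
\|\bU\|_\infty^2\le\frac1{3\pi}\|\nabla\bU\|_2\|A_\Omega\bU\|_2
\end{equation}
holds on every domain $\Omega\subset\R^3$, and reduced it to a conjecture on the Green function of the Stokes resolvent. With any universal constant, \eqref{Xie} would bound the convective term $\bU\cdot\nabla\bU$ in $L^2$ independently of the boundary. We refer to Heywood \cite{Hey01} for the conjecture and its role in the Navier--Stokes theory.

Inequality \eqref{Xie} is the end of two scales of second order inequalities of CKN type:
\begin{align}
\|\bU\|_q&\le C\|\nabla\bU\|_2^{\frac12+\frac3q}\|A_\Omega\bU\|_2^{\frac12-\frac3q},&&6\le q\le\infty,\label{GN}\\
\int_\Omega\frac{|\bU|^2}{|x-y|^\sigma}dx&\le C\|\nabla\bU\|_2^{4-\sigma}\|A_\Omega\bU\|_2^{\sigma-2},&&2\le\sigma<3,\quad y\in\R^3.\label{CKN}
\end{align}
The case $q=6$ is Sobolev's inequality and the case $\sigma=2$ is \eqref{HL}. With the Dirichlet Laplacian in place of $A_\Omega$, both scales hold on every domain, with constants depending only on $q$ and $\sigma$. This follows from Theorem \ref{TXie}, by H\"older's inequality for \eqref{GN}, and by splitting the integral at $|x-y|=\|\nabla u\|_2/\|\Delta u\|_2$ for \eqref{CKN}.

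\subsection{Boundedness of solutions in arbitrary domains}
Behind \eqref{Xie} there is a qualitative question: is a slow viscous flow in a bounded container, driven by a smooth force, necessarily bounded? The answer is yes in three-dimensional Lipschitz domains, by the work of Shen \cite{She95} and Brown and Shen \cite{BS95}. Conical points were analysed by Kozlov, Maz'ya and Schwab \cite{KMS94}.

For other equations without a maximum principle there are positive results in arbitrary domains. Mayboroda and Maz'ya \cite{MM09,MM14} proved sharp boundedness theorems for the polyharmonic equations. Luo and Maz'ya \cite{LM10} studied the Lam\'e system
\begin{equation}\label{Lame}
-\Delta\bU-\alpha\nabla\dv\bU=\bF\quad\text{in }\Omega\subset\R^3,\qquad\bU=0\quad\text{on }\partial\Omega .
\end{equation}
For $\alpha$ in an interval which is approximately $(-0.194,1.524)$, they showed that solutions are continuous at each boundary point $x_*$ satisfying Wiener's condition
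\begin{equation}\label{Wiener}
\int_0^1\capa\big(\overline B(x_*,t)\setminus\Omega\big)\frac{dt}{t^2}=\infty .
\end{equation}
They also showed that the weighted positivity used in their proof fails for large $\alpha$. The Stokes system is the limit $\alpha\to\infty$. We are not aware of any earlier proof or disproof of \eqref{Xie}, or of boundedness in arbitrary three-dimensional domains for the Stokes system or for \eqref{Lame} with large $\alpha$.

\subsection{Main results}
Let $\Omega\subset\R^3$ be a bounded domain and $\bF\in L^2$. The \emph{Stokes velocity} in $\Omega$ is the weak solution of
\[
-\Delta\bU+\nabla p=\bF,\quad\dv\bU=0\quad\text{in }\Omega,\qquad\bU=0\quad\text{on }\partial\Omega .
\]
It is continuous inside $\Omega$, and $\|A_\Omega\bU\|_2\le\|\bF\|_2$. A \emph{smooth obstacle} is the closure of a bounded open set with $C^\infty$ boundary whose complement is connected.

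\begin{theorem}\label{thm:main}
Let $\Omega_0\subset\R^3$ be a bounded domain, $\bF\in L^2(\Omega_0)$, and let $x_0\in\Omega_0$ be a point where the Stokes velocity in $\Omega_0$ is not zero. Every neighborhood of $x_0$ contains pairwise disjoint smooth obstacles $K_0,K_1,\dots$, shrinking to a point $x_*$, such that
\begin{equation}\label{Omega}
\Omega:=\Omega_0\setminus\Big(\{x_*\}\cup\bigcup_{k\ge0}K_k\Big)
\end{equation}
is a domain, \eqref{Wiener} holds, and the Stokes velocity $\bU$ in $\Omega$ satisfies
\begin{equation}\label{blow}
\limsup_{t\to0}\ t^{\gamma}\fint_{B(x_*,t)}|\bU|\,dx=\infty\qquad\text{for every }\gamma<\tfrac12 .
\end{equation}
In particular $\bU\notin L^q(\Omega)$ for every $q>6$, and $\int_\Omega|\bU|^2|x-x_*|^{-\sigma}dx=\infty$ for every $\sigma>2$.
\end{theorem}

The three exponents $\frac12$, $6$ and $2$ are optimal, since the corresponding quantities are finite for every function in $H^1_0(\Omega)$. In these scales the equation gives nothing beyond the finiteness of the energy.

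The force may be taken in $C_c^\infty(\Omega)$. Indeed, let $\bF$ be smooth and supported in a closed ball in $\Omega_0$, with $\int\bF\ne0$. If the velocity vanished outside the ball, the pressure would be constant there, and integrating the equation would give $\int\bF=0$. So $x_0$ can be chosen outside the support of $\bF$.

\begin{corollary}\label{cor:Xie}
Xie's conjecture \eqref{Xie} is false. There is a bounded domain on which, for every $q>6$ and every $\sigma>2$, neither \eqref{GN} nor \eqref{CKN} holds with a finite constant. Moreover, for these exponents no constant is valid for all smooth subdomains of the unit ball.
\end{corollary}

The singularity persists in the presence of convection, and it also affects the most slowly decaying mode of the Stokes semigroup.

\begin{theorem}\label{thm:NS}
Let $\Omega_0\subset\R^3$ be a bounded domain.
\begin{itemize}
\item[(i)] If $\|\bF\|_2$ is small enough, depending only on $\Omega_0$, then Theorem \ref{thm:main} holds with the Stokes velocity replaced by the unique weak solution of the steady Navier--Stokes equations.
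\item[(ii)] If the first Stokes eigenvalue of $\Omega_0$ is simple, then there is a domain of the form \eqref{Omega}, satisfying \eqref{Wiener}, which has a first Stokes eigenfunction satisfying \eqref{blow}.
\end{itemize}
\end{theorem}

The hypothesis in (ii) holds for generic domains \cite{CKL16}. In the resulting domain no norm $\|A_\Omega^k\bU\|_2$ controls $\|\bU\|_q$ for $q>6$, and $e^{-tA_\Omega}$ does not map $L^2$ into $L^q$ for any $t>0$.

\begin{theorem}\label{thm:Lame}
There is $\alpha_0>0$ with the following property. Let $\alpha\ge\alpha_0$, let $\Omega_0$ be a bounded domain, $\bF\in L^2(\Omega_0)$, and suppose that the solution of \eqref{Lame} in $\Omega_0$ is not zero at $x_0$. Then there is a domain of the form \eqref{Omega}, with the obstacles arbitrarily close to $x_0$, such that \eqref{Wiener} holds and the solution of \eqref{Lame} in $\Omega$ is unbounded near $x_*$.
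\end{theorem}

Here too one may take $\bF\in C_c^\infty(\Omega)$. Thus the theorem of Luo and Maz'ya does not extend to all elastic constants. We make no attempt to estimate $\alpha_0$.

All these results are deduced from a statement about one obstacle. For a compact set $K\subset B_2$, let $\bU_K$ be the Stokes flow past $K$ with velocity $e_3$ at infinity; see \eqref{UK}. The energy estimate gives $\int_B|\bU_K|\le Ca^{5/2}$ for every ball $B\subset B_2$ of radius $2a$, with an absolute constant. For the harmonic analogue of $\bU_K$ the maximum principle gives $Ca^3$. For Stokes flow the energy exponent cannot be improved.

\begin{theorem}\label{thm:obstacle}
Let $\epsilon>0$. There are arbitrarily small numbers $a>0$ for which one can find a smooth obstacle $K\subset B_2$ and a ball $B=B(z,2a)\subset B_2$ such that
\begin{equation}\label{gain}
\int_B|\bU_K|\,dx\ \ge\ a^{\frac52+\epsilon},
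\end{equation}
and $K$ contains a flat annulus with center $z$ and radii $a$ and $2a$. In particular, the speed of a Stokes flow past an obstacle can exceed its speed at infinity by an arbitrarily large factor.
\end{theorem}

\subsection{Notation and conventions}
We write $x=(x',x_3)$ and identify $\R^2$ with the plane $\{x_3=0\}$. We put $B_t=B(0,t)$, and $B^\pm(z,t)=B(z,t)\cap\{\pm x_3>0\}$ for $z\in\R^2$. Vector fields are printed in bold.

For an open set $\Omega$, $C^\infty_{c,\sigma}(\Omega)$ is the space of smooth solenoidal fields with compact support in $\Omega$. We let $\cV(\Omega)$ be its closure in $\dot H^1(\R^3)^3\subset L^6$, with the scalar product $\langle\bU,\bV\rangle=\int\nabla\bU:\nabla\bV$. Fields are extended by zero, and $\Pi_\Omega$ is the orthogonal projection onto $\cV(\Omega)$.

The Stokes velocity is the element $\bU\in\cV(\Omega)$ with $\langle\bU,\bV\rangle=\int\bF\cdot\bV$ for all $\bV\in\cV(\Omega)$. The field $A_\Omega\bU$ is the projection of $\bF$ onto the $L^2$-closure of $C^\infty_{c,\sigma}(\Omega)$. If $\Omega'\subset\Omega$, the Stokes velocity in $\Omega'$ is $\Pi_{\Omega'}\bU$.

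\subsection{Strategy}
We describe the mechanism informally, ignoring small powers of the parameter $r$. Place a thin flat tree, with $1/r$ leaves of size $r$, across a uniform stream. The tree hardly slows the fluid, so the pressure on each leaf has size $1/r$. Open a hole of size $r$ in each leaf, as in a Pitot tube. Connect all the holes, through shallow ducts behind the branches, to one orifice at the root.

A hole of radius $t$ under a pressure difference $P$ carries a flux of order $Pt^3$. The holes together are therefore matched by an orifice of radius $a$ with $a^3=r^{-1}r^3$. The speed in this orifice is $a/r=a^{-1/2}$.

To make this rigorous we use Roscoe's classical observation \cite{Ros49} that the flow across a flat plate is given by one harmonic function. The maximum principle then bounds the pressure from below. The ducts and holes are handled by energy estimates.

Section \ref{sec:pre} contains the preliminaries. In Section \ref{sec:tree} we estimate the pressure on the tree, and in Section \ref{sec:res} we prove Theorem \ref{thm:obstacle}. In Section \ref{sec:iter} we nest rescaled obstacles and prove Theorems \ref{thm:main} and \ref{thm:NS}. Section \ref{sec:Lame} treats the Lam\'e system.

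\section{Preliminaries}\label{sec:pre}

\subsection{Classical facts and a solenoidal cut-off}
We use the following results, for which we refer to \cite[Chapters III and IV]{Gal11}. In (B) and (N), $G$ is a bounded Lipschitz domain, and $C_G$ is invariant under similarities.
\begin{itemize}
\item[(B)] (Bogovski\u\i\ \cite{Bog79}.) There is a linear operator $\cB_G$ from the functions of mean zero in $L^2(G)$ to $H^1_0(G)^3$, with $\dv\cB_Gg=g$ and $\|\nabla\cB_Gg\|_2\le C_G\|g\|_2$. It sends $C_c^\infty(G)$ functions to $C_c^\infty(G)$ fields.
\item[(N)] If $\bZ\in H^1(G)$ and $\nabla\pi=\Delta\bZ$ in $G$, then $\pi\in L^2(G)$ and $\|\pi-\fint_G\pi\|_{L^2(G)}\le C_G\|\nabla\bZ\|_{L^2(G)}$.
\item[(R)] If $(\bZ,\pi)\in H^1\times L^2$ solves the homogeneous Stokes system in $B^+(z,t)$, and $\bZ=0$ on the flat part of the boundary, then $(\bZ,\pi)$ is smooth up to that part, and
\[
\sup_{B^+(z,t/2)}\big(|\nabla\bZ|^2+|\pi|^2\big)\le Ct^{-3}\int_{B^+(z,t)}\big(|\nabla\bZ|^2+|\pi|^2\big)dx .
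\]
In the interior, the map from $\bF$ to the Stokes velocity is bounded from $L^2$ to $H^2_{\rm loc}$.
\item[(H)] (Heywood \cite{Hey76}.) If $\Omega$ is a smooth bounded or exterior domain, then $\cV(\Omega)$ contains every solenoidal field in $\dot H^1_0(\Omega)^3$.
\end{itemize}

Fix $\chi\in C_c^\infty(B_4)$ equal to $1$ near $\overline B_3$. For a solenoidal field $\bV\in H^1(B_4)$ put
\[
T\bV:=\chi\bV-\cB_{B_4\setminus\overline B_3}(\bV\cdot\nabla\chi).
\]
This field is solenoidal and equals $\bV$ in $B_3$. It lies in $C^\infty_{c,\sigma}(B_4)$ when $\bV$ is smooth. Let $T_{y,s}$ be the same operator transplanted to $B(y,4s)$. Then
\begin{equation}\label{T1}
\|\nabla T_{y,s}\bV\|_2\le C\big(\|\nabla\bV\|_{L^2(B(y,4s))}+s^{-1}\|\bV\|_{L^2(B(y,4s))}\big),
\end{equation}
and, by density,
\begin{equation}\label{T2}
\bV-T_{y,s}\bV\in\cV\big(\Omega\setminus\overline B(y,2s)\big)\qquad\text{if }\bV\in\cV(\Omega),\ B(y,4s)\subset\Omega .
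\end{equation}
For solenoidal $\bV\in\dot H^1(\R^3)^3$ we also have
\begin{equation}\label{T3}
\|\nabla(\bV-T_{0,s}\bV)\|_2\le C\big(\|\nabla\bV\|_{L^2(\R^3\setminus B_{3s})}+s^{-1}\|\bV\|_{L^2(B_{4s}\setminus B_{3s})}\big),
\end{equation}
which tends to $0$ as $s\to\infty$. By mollification, a solenoidal field in $\dot H^1$ which vanishes near a compact set $K$ therefore belongs to $\cV(\R^3\setminus K)$.

\subsection{The flow past an obstacle}
Let $\bE:=Te_3$. For a compact set $K\subset B_2$ define
\begin{equation}\label{UK}
\bW_K:=\bE-\Pi_{\R^3\setminus K}\bE,\qquad\bU_K:=e_3-\bW_K .
\end{equation}
Thus $\bU_K$ vanishes on $K$ and solves the homogeneous Stokes system outside $K$. We shall twice use the following consequence of Pythagoras' theorem. If $\bY$ is orthogonal to $\cV(\Omega)$, then
\begin{equation}\label{Pyth}
\|\nabla(\bE-\Pi_\Omega\bE-\bY)\|_2\le\|\nabla(\bW-\bY)\|_2\qquad\text{for all }\bW\in\bE+\cV(\Omega).
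\end{equation}

\begin{lemma}\label{lem:transfer}
There is an absolute constant $C$ such that the following holds for all compact sets $K\subset B_2$.
\begin{itemize}
\item[(i)] $\|\nabla\bW_K\|_2+\|\bW_K\|_4\le C$.
\item[(ii)] If $\Omega\supset B_R$ with $R\ge8$, and $\bU\in\cV(\Omega)$, then
\[
\|\nabla(\bU-\Pi_{\Omega\setminus K}\bU-\bW_K)\|_2\le C\big(\|\bU-e_3\|_{H^1(B_4)}+R^{-1/2}\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Clearly $\|\nabla\bW_K\|_2\le\|\nabla\bE\|_2$. For $\bV\in\cV(\R^3)$, \eqref{T1} and \eqref{T2} give
\[
|\langle\bW_K,\bV\rangle|=|\langle\bW_K,T\bV\rangle|\le C\|\bV\|_{H^1(B_4)} .
\]
By the Hahn--Banach theorem, $\bW_K$ is the whole-space Stokes solution with a force $\bF_0-\dv\bF_1$, where $\bF_0,\bF_1$ are supported in $\overline B_4$ and have $L^2$-norms at most $C$. The Oseen tensor is homogeneous of degree $-1$, so
\begin{equation}\label{decay}
|\bW_K(x)|+|x||\nabla\bW_K(x)|\le C|x|^{-1}\qquad\text{for }|x|\ge5 .
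\end{equation}
Together with Sobolev's inequality this proves (i).

Let $\Pi=\Pi_{\Omega\setminus K}$. By \eqref{T2},
\[
(I-\Pi)\bU=(I-\Pi)T\bU=(I-\Pi)\bE+(I-\Pi)T(\bU-e_3),
\]
and the last term is bounded by \eqref{T1}. The field $T_{0,R/4}\bW_K$ lies in $\bE+\cV(\Omega\setminus K)$, and $\bW_K$ is orthogonal to $\cV(\Omega\setminus K)$. Hence \eqref{Pyth}, \eqref{T3} and \eqref{decay} give $\|\nabla((I-\Pi)\bE-\bW_K)\|_2\le CR^{-1/2}$.
\end{proof}

\subsection{Flat plates}
Let $E\subset\R^2\cap B_2$ be a finite union of compact convex planar sets with nonempty interior. Let $h_E\in\dot H^1(\R^3)$ be its Newtonian capacitary potential. It is continuous, even in $x_3$ and harmonic off $E$. It satisfies $0\le h_E\le1$, with $h_E=1$ on $E$. Following \cite{Ros49}, put
\begin{equation}\label{Roscoe}
\phi:=1-h_E,\qquad\bV_E:=\phi e_3-x_3\nabla\phi,\qquad p_E:=-2\partial_3\phi,\qquad\bH_E:=e_3-\bV_E .
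\end{equation}
Over the interior of $E$, the odd extension $\tilde\phi$ of $\phi|_{x_3>0}$ is harmonic and bounded by $1$. Derivatives on $E$ will always be taken from above.

\begin{lemma}\label{lem:plate}
The field $\bH_E$ belongs to $\cV(\R^3)$ and is orthogonal to $\cV(\R^3\setminus E)$. For two plates, $\|\nabla(\bH_E-\bH_{E'})\|_2\le2\|\nabla(h_E-h_{E'})\|_2$. The pair $(\bV_E,p_E)$ solves the homogeneous Stokes system for $x_3>0$, and at interior points of $E$
\begin{equation}\label{traction}
\bV_E=0,\qquad\partial_3\bV_E-p_Ee_3=2\partial_3\phi\,e_3 .
\end{equation}
\end{lemma}

\begin{proof}
The measure $\mu=-\Delta h_E$ is carried by $\R^2$, so $\widehat\mu$ does not depend on $\xi_3$. Since $\bH_E=h_Ee_3-x_3\nabla h_E$ and $\widehat h_E=\widehat\mu/|\xi|^2$,
\[
\widehat\bH_E=\frac{\widehat\mu}{|\xi|^2}e_3+\widehat\mu\,\partial_{\xi_3}\frac{\xi}{|\xi|^2}=2\Big(e_3-\frac{\xi_3\,\xi}{|\xi|^2}\Big)\widehat h_E .
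\]
Thus $\bH_E$ is twice the solenoidal projection of $h_Ee_3$. Consequently $\langle\bH_E,\bV\rangle=2\int V_3\,d\mu$ for $\bV\in C^\infty_{c,\sigma}(\R^3)$, and the first two sentences follow. For $x_3>0$ we have $\Delta\bV_E=-2\nabla\partial_3\phi=\nabla p_E$. Finally $\partial_3\bV_E=\partial_3\phi\,e_3-\nabla\phi-x_3\nabla\partial_3\phi$, which vanishes in the interior of $E$ because $\phi=0$ there.
\end{proof}

\section{The dyadic tree: estimates of the pressure}\label{sec:tree}

In this section and the next we fix $\delta\in(0,\frac18)$, and $J$ is a large integer. The constants $C,c>0$ may depend on $\delta$, but never on $J$. We set
\[
r:=2^{-J},\qquad n:=2^J,\qquad\kappa:=r^\delta .
\]

\subsection{The plate}
Consider the nodes
\[
y_{j,k}:=\big((k-\tfrac12)2^{-j},\,2^{-j},\,0\big),\qquad0\le j\le J,\quad1\le k\le2^j,
\]
and give $y=y_{j,k}$ the scale $\ell_y:=2^{-j}$. For $j<J$, join $y_{j,k}$ by segments to $y_{j+1,2k-1}$ and to $y_{j+1,2k}$. These are the edges of generation $j$. Such an edge $S$ has the scale $\ell_S:=2^{-j}$ and the length $\frac{\sqrt5}4\ell_S$. The root is $z_0:=y_{0,1}$, and the leaves are $z_i:=y_{J,i}$, $1\le i\le n$.

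Let $\varrho(x):=(x_2^2+x_3^2)^{1/2}$ and $\cN_S:=\{x\in\R^3:\dist(x,S)<\ell_S/8\}$. Then
\begin{equation}\label{Whitney}
\tfrac38\ell_S<\varrho<\tfrac98\ell_S\qquad\text{in }\cN_S .
\end{equation}
Hence the sets $\cN_S$ have bounded overlap, and those which meet have comparable scales. For $0<\theta\le\frac1{16}$ define
\[
E=E(\theta):=\bigcup_S\{x'\in\R^2:\dist(x',S)\le\theta\ell_S\},
\]
and let $\phi$ be as in \eqref{Roscoe}.

\begin{lemma}\label{lem:pressure}
If $\theta$ is small enough, depending only on $\delta$, then
\[
\tfrac1{16}r^{\delta-1}\le2\partial_3\phi(z_i)\le Cr^{-1}\qquad(1\le i\le n).
\]
\end{lemma}

\begin{proof}
The upper bound holds because $\tilde\phi$ is harmonic and bounded by $1$ in $B(z_i,2\theta r)$.

For the lower bound we construct a subsolution. Let $g_S(x):=\int_S|x-y|^{-1}ds_y$, which is harmonic off $S$. If $\dist(x,S)\le\theta\ell_S$, then
\[
g_S(x)\ge\int_0^{\ell_S/4}\frac{dt}{\theta\ell_S+t}=\log\Big(1+\frac1{4\theta}\Big)=:L .
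\]
Choose $\chi_S\in C_c^\infty(\cN_S)$ with $0\le\chi_S\le1$, equal to $1$ where $\dist(x,S)\le\ell_S/16$, all obtained from one function by similarities. Off $S$ we have $|\Delta(\chi_Sg_S)|\le C_0\ell_S^{-2}$, with $C_0$ absolute. Put
\[
\psi:=\varrho^\delta-\frac2L\sum_S\ell_S^\delta\chi_Sg_S .
\]
By \eqref{Whitney}, $\psi\le0$ on $E$. Since $\Delta\varrho^\delta=\delta^2\varrho^{\delta-2}$, we have
\[
\Delta\psi\ge(\delta^2-C_1/L)\varrho^{\delta-2}\qquad\text{off }E\cup\{\varrho=0\},
\]
with $C_1$ absolute. Near the axis $\{\varrho=0\}$, $\psi$ equals the subharmonic function $\varrho^\delta$. We now fix $\theta$ so that $L\ge C_1\delta^{-2}$. Then $\psi$ is subharmonic in $\R^3\setminus E$.

On $\partial B_4$ we have $\psi\le4$, and $\phi\ge\frac12$ because $h_E\le2/|x|$. The maximum principle gives $\phi\ge\psi/8$ in $B_4\setminus E$.

The point $z_i+re_3$ lies in no $\cN_S$. Indeed, its height would force $\ell_S>8r$, whereas \eqref{Whitney} would force $\ell_S<4r$. Hence $\phi(z_i+re_3)\ge r^\delta/8$. Harnack's inequality in the ball $B(z_i+re_3,r)$ gives
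\[
\phi(z_i+te_3)\ge\frac t{4r}\phi(z_i+re_3)\qquad(0<t<r).
\]
Dividing by $t$ and letting $t\to0$ completes the proof.
\end{proof}

From now on $\theta$ is fixed as in Lemma \ref{lem:pressure}, and $J$ is so large that $\kappa\le\theta/4$.

\subsection{Thickening the plate from below}
Define
\[
\cO_S:=\{x:\dist(x',S)<\tfrac12\theta\ell_S,\ -\kappa\ell_S<x_3<0\},\qquad\cO:=\bigcup_S\cO_S,\qquad M:=E\cup\overline\cO .
\]
The set $\cO$ will be the reservoir. For the moment we regard $M\subset B_2$ as a solid obstacle.

\begin{lemma}\label{lem:thick}
One has $\|\nabla(\bU_M-\bV_E)\|_2^2\le C\kappa^3J$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:plate}, $\bH_E$ is orthogonal to $\cV(\R^3\setminus M)$. By \eqref{Pyth}, it is enough to find a solenoidal field $\bY$, vanishing near $M$, with $e_3-\bY\in\dot H^1$ and $\|\nabla(\bY-\bV_E)\|_2^2\le C\kappa^3J$.

We start from the slightly larger plate $E'=E(\theta')$, where $\theta<\theta'<2\theta$. As $\theta'\downarrow\theta$,
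\[
\|\nabla(h_{E'}-h_E)\|_2^2=\capa E'-\capa E\to0 .
\]
By Lemma \ref{lem:plate} we may fix $\theta'$ so that $\|\nabla(\bV_{E'}-\bV_E)\|_2^2\le\kappa^3$. In the rest of this proof, $\tilde\phi$ is the odd extension associated with $E'$.

For an $\R^2$-valued function $\bA$, the field $\cD\bA:=(\partial_3\bA,-\dv'\bA)$ is solenoidal. For $x'$ in the interior of $E'$ let
\[
\bA(x):=-\sgn(x_3)\int_0^{x_3}t\,\nabla'\tilde\phi(x',t)\,dt .
\]
The horizontal part of $\bV_{E'}$ is $\partial_3\bA$. Since $\bV_{E'}$ is solenoidal and vanishes on the plate, $\bV_{E'}=\cD\bA$ over the interior of $E'$. Now $\nabla'\tilde\phi=0$ on the plate, so the interior estimates for $\tilde\phi$ give
\begin{equation}\label{Aest}
|\nabla^k\bA|\le C\ell_S^{-2}|x_3|^{3-k},\quad k=0,1,2,\qquad\text{if }\dist(x',S)\le\tfrac34\theta\ell_S,\ |x_3|\le\ell_S .
\end{equation}
In particular $\bA$ is locally in $H^2$ across the plate.

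Choose $\zeta_S$ equal to $1$ near $\overline\cO_S$, with $|\nabla^k\zeta_S|\le C(\kappa\ell_S)^{-k}$ for $k\le2$, and supported in
\[
\{\dist(x',S)\le\tfrac34\theta\ell_S,\ |x_3|\le2\kappa\ell_S\}\subset\cN_S .
\]
Let $\zeta:=1-\prod_S(1-\zeta_S)$. By \eqref{Aest} and the bounded overlap, $|\nabla^2(\zeta\bA)|\le C\kappa/\ell_S$ on the support of $\zeta_S$. This support has volume at most $C\kappa\ell_S^3$. Therefore
\[
\|\nabla\cD(\zeta\bA)\|_2^2\le C\kappa^3\sum_S\ell_S=2C\kappa^3J .
\]

Finally let $\zeta'_\tau(x):=\chi_1(x')\chi_2(x_3/\tau)$. Here $\chi_1$ is smooth, equals $1$ near $E$ and is supported in the interior of $E'$, while $\chi_2\in C_c^\infty(\R)$ equals $1$ near $0$. Since $\bA$ vanishes to third order on the plate, $\|\nabla\cD((1-\zeta)\zeta'_\tau\bA)\|_2\to0$ as $\tau\to0$, with $J$ and $\theta'$ fixed. The function $\zeta+(1-\zeta)\zeta'_\tau$ equals $1$ near $M$. Thus, for small $\tau$, the field
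\[
\bY:=\bV_{E'}-\cD\big((\zeta+(1-\zeta)\zeta'_\tau)\bA\big)
\]
has the required properties.
\end{proof}

\section{The reservoir: proof of Theorem \ref{thm:obstacle}}\label{sec:res}

\subsection{The obstacle}
By Lemma \ref{lem:pressure}, the $n$ numbers $2\partial_3\phi(z_i)$ are covered by at most $CJ^2$ intervals of the form $[P,(1+1/J)P]$. We can therefore choose a number $P$ and a set $I\subset\{1,\dots,n\}$ of cardinality $m$ such that
\begin{equation}\label{select}
P\ge\tfrac1{16}r^{\delta-1},\qquad m\ge\frac{cn}{J^2},\qquad|2\partial_3\phi(z_i)-P|\le\frac PJ\quad(i\in I).
\end{equation}
Put
\begin{equation}\label{radii}
\rho:=\kappa^2r,\qquad a:=n^{1/3}\rho=r^{\frac23+2\delta}.
\end{equation}
For $i\in I$ let $D_i\subset\R^2$ be the open disc with center $z_i$ and radius $\rho$. Let $D_0$ be the open disc with center $z_0$ and radius $a$. For large $J$ we have $2\rho\le\kappa r/2$ and $2a\le\kappa/2$, so these discs lie well inside the roof of the reservoir. We hollow out $M$ and pierce the roof:
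\[
K:=M\setminus\Big(\cO\cup D_0\cup\bigcup_{i\in I}D_i\Big).
\]
This set is compact. We write $X:=\cV(\R^3\setminus K)$.

Every $\bV\in X$ vanishes on the flat annulus of radii $\rho$ and $2\rho$ around $z_i$, and on the flat annulus of radii $a$ and $2a$ around $z_0$. The trace and Poincar\'e inequalities give, after scaling,
\begin{equation}\label{trace}
\int_{D_i}|\bV|\le C\rho^{\frac32}\|\nabla\bV\|_{L^2(B^+(z_i,2\rho))},\qquad\int_{D_0}|\bV|\le Ca^{\frac32}\|\nabla\bV\|_{L^2(B^+(z_0,2a))},
\end{equation}
and these half-balls are disjoint.

If $\bV\in C^\infty_{c,\sigma}(\R^3\setminus K)$, then $\bV1_{\cO}$ is smooth and solenoidal in the lower half-space, and its trace on $\R^2$ is supported in the discs. So its total flux through them is zero. By density,
\begin{equation}\label{Q}
Q(\bV):=\sum_{i\in I}\int_{D_i}V_3\,dx'=-\int_{D_0}V_3\,dx'\qquad\text{for all }\bV\in X .
\end{equation}
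We denote by $\|\cdot\|$ the norm of a linear functional on $X$.

\subsection{The resistance of the circuit}
The next lemma says that the resistance of the ducts is at most comparable to that of the holes.

\begin{lemma}\label{lem:Q}
One has $\|Q\|^2\ge c\,m\rho^3$.
\end{lemma}

\begin{proof}
We construct $\bY\in C^\infty_{c,\sigma}(\R^3\setminus K)$ with $Q(\bY)=1$ and $\|\nabla\bY\|_2^2\le C/(m\rho^3)$.

For each node $y$ choose $\beta_y\in C_c^\infty(B^-(y,\kappa\ell_y/2))$ with $\int\beta_y=1$ and $\|\beta_y\|_2^2\le C(\kappa\ell_y)^{-3}$. This half-ball is contained in $\cO_S$ for each edge $S$ having $y$ as an endpoint.

\emph{Step 1: the holes.} Let $i\in I\cup\{0\}$, and let $t_i$ be the radius of $D_i$. Take the field
\[
t_i^{-2}\,\eta\Big(\frac{x-z_i}{t_i}\Big)e_3,
\]
where $\eta\in C_c^\infty(B_1)$ is fixed, independent of $x_3$ near $\R^2$, and satisfies $\int\eta(x',0)dx'=1$. Its flux through $D_i$ is $1$. Its divergence is $g_i^++g_i^-$, with $g_i^\pm\in C_c^\infty(B^\pm(z_i,t_i))$ and $\int g_i^\pm=\mp1$. Add to it the solution, given by (B) in $B^-(z_i,\kappa\ell_{z_i}/2)$, of the divergence equation with right-hand side $\beta_{z_i}-g_i^-$. We obtain a smooth field $\bY_i$, compactly supported in $B(z_i,\kappa\ell_{z_i}/2)\setminus K$, with flux $1$ through $D_i$ and
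\[
\dv\bY_i=g_i^++\beta_{z_i},\qquad\|\nabla\bY_i\|_2^2+\|g_i^+\|_2^2\le Ct_i^{-3}.
\]

\emph{Step 2: the ducts.} Up to an isometry, $\cO_S$ is the image of one fixed convex domain under $\Lambda=\ell_S\operatorname{diag}(1,1,\kappa)$. The substitution $\bV\mapsto\Lambda\bV(\Lambda^{-1}\cdot)$ shows that (B) holds in $\cO_S$ with the constant $C/\kappa$. If $S$ joins $y$ to its child $y'$, we thus obtain $\bY_S\in C_c^\infty(\cO_S)^3$ with
\[
\dv\bY_S=\beta_y-\beta_{y'},\qquad\|\nabla\bY_S\|_2^2\le C\kappa^{-5}\ell_S^{-3}.
\]
Let $m_S$ be the number of $i\in I$ such that the path from $z_0$ to $z_i$ contains $S$. Then $m_S\le\ell_S/r$, and the numbers $m_S$ of one generation add up to $m$. Hence
\[
\sum_S\frac{m_S^2}{m^2}\|\nabla\bY_S\|_2^2\le\frac{C\kappa^{-5}}{mr}\sum_{j<J}4^j\le\frac{C\kappa^{-5}}{mr^3}\le\frac{C}{m\rho^3}.
\]

\emph{Step 3: closing the circuit.} Put
\[
\bY':=\frac1m\sum_{i\in I}\bY_i-\bY_0+\sum_S\frac{m_S}m\bY_S .
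\]
The functions $\beta_y$ cancel along each path, so that $\dv\bY'=g:=\frac1m\sum_{i\in I}g_i^+-g_0^+$. This function belongs to $C_c^\infty(B^+(0,4))$ and has mean zero. The supports have bounded overlap and $a^3\ge m\rho^3$, so
\[
\|\nabla\bY'\|_2^2+\|g\|_2^2\le\frac{C}{m\rho^3}.
\]
The upper half-space does not meet $K$. Therefore $\bY:=\bY'-\cB_{B^+(0,4)}g$ is the required field.
\end{proof}

\subsection{The driving force}
We compare the flow past $K$ with the flow past the solid body $M$. By \eqref{UK}, $\bU_K-\bU_M\in X$ and $\bU_K$ is orthogonal to $X$. Thus
\begin{equation}\label{residual}
\langle\bU_K-\bU_M,\bV\rangle=\cR(\bV):=-\langle\bU_M,\bV\rangle\qquad(\bV\in X).
\end{equation}

\begin{lemma}\label{lem:R}
For large $J$ one has $\|\cR-PQ\|\le\frac12P\|Q\|$.
\end{lemma}

\begin{proof}
Let $p_M$ be a pressure for $\bU_M$ in $\R^3\setminus M$. The pair $\bZ:=\bU_M-\bV_E$, $\pi:=p_M-p_E$ solves the homogeneous Stokes system in the upper half-space, and $\bZ=0$ on $E$. Normalize $p_M$ so that $\pi$ has mean zero in $B^+(0,4)$. By (N) and Lemma \ref{lem:thick},
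\[
\int_{B^+(0,4)}\big(|\nabla\bZ|^2+|\pi|^2\big)dx\le C\kappa^3J .
\]
We apply (R) in the disjoint half-balls $B^+(z_i,\theta r)$, and in $B^+(z_0,\theta)$. This gives
\begin{equation}\label{Zerr}
\sum_{i\in I}\sup_{D_i}\big(|\nabla\bZ|^2+|\pi|^2\big)\le Cr^{-3}\kappa^3J,\qquad\sup_{D_0}\big(|\nabla\bZ|^2+|\pi|^2\big)\le C .
\end{equation}

Let $\bV\in C^\infty_{c,\sigma}(\R^3\setminus K)$. It vanishes near $\partial M$ except at the discs, and $\nabla\bU_M=0$ almost everywhere in $M$. An integration by parts in $\R^3\setminus M$ gives
\[
\cR(\bV)=\sum_{i\in I\cup\{0\}}\int_{D_i}\btau\cdot\bV\,dx',\qquad\btau:=\partial_3\bU_M-p_Me_3 .
\]
By \eqref{traction},
\[
\btau=2\partial_3\phi\,e_3+\partial_3\bZ-\pi e_3 .
\]
The interior estimates for $\tilde\phi$ show that $|\partial_3\phi|\le C$ on $D_0$, and that
\[
|\partial_3\phi-\partial_3\phi(z_i)|\le C\rho r^{-2}=C\kappa^2r^{-1}\qquad\text{on }D_i,\ i\in I .
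\]
Combining these bounds with \eqref{select}, \eqref{trace} and \eqref{Zerr}, we obtain from the Cauchy--Schwarz inequality
\begin{align*}
\|\cR-PQ\|^2&\le C\rho^3\sum_{i\in I}\sup_{D_i}|\btau-Pe_3|^2+Ca^3\sup_{D_0}|\btau|^2\\
&\le C\rho^3\Big(\frac{mP^2}{J^2}+\frac{m\kappa^4}{r^2}+\frac{\kappa^3J}{r^3}+n\Big).
\end{align*}
By Lemma \ref{lem:Q}, \eqref{select} and $\kappa=r^\delta$,
\[
\frac{\|\cR-PQ\|^2}{P^2\|Q\|^2}\le C\big(J^{-2}+r^{2\delta}+J^3r^\delta+J^2r^{2-2\delta}\big).
\]
The right-hand side tends to $0$ as $J\to\infty$.
\end{proof}

\subsection{Conclusion}
Let $\bG\in X$ represent $Q$, so that $Q(\bG)=\|Q\|^2$ and $\|\nabla\bG\|_2=\|Q\|$. Since $\bU_M=0$ on $D_0$, the identities \eqref{Q} and \eqref{residual} and Lemma \ref{lem:R} give
\[
-\int_{D_0}\bU_K\cdot e_3\,dx'=Q(\bU_K-\bU_M)=\cR(\bG)\ge\tfrac12P\|Q\|^2 .
\]
By \eqref{radii}, $a^3=n\rho^3$ and $a^{3/2}=r^{1+3\delta}$. So Lemma \ref{lem:Q} and \eqref{select} yield, for large $J$,
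\[
\Big|\int_{D_0}\bU_K\cdot e_3\,dx'\Big|\ge cJ^{-2}r^{\delta-1}a^3=cJ^{-2}r^{4\delta}a^{\frac32}\ge a^{\frac32+7\delta}.
\]
The field $\bU_K$ is solenoidal and vanishes on the annulus around $D_0$. The same flux therefore crosses the upper hemisphere with center $z_0$ and radius $t$, for each $t\in(a,2a)$. Integrating in $t$,
\begin{equation}\label{pregain}
\int_{B(z_0,2a)}|\bU_K|\,dx\ge a^{\frac52+7\delta}.
\end{equation}

It remains to make the obstacle smooth. Let $G$ be the unbounded component of $\R^3\setminus K$. On any other component $\bE$ is constant, so $\Pi_{\R^3\setminus K}\bE=\Pi_G\bE$. Exhaust $G$ by an increasing sequence of smooth exterior domains $G_j\supset\R^3\setminus B_2$. The union of the spaces $\cV(G_j)$ is dense in $\cV(G)$, hence $\Pi_{G_j}\bE\to\Pi_G\bE$ in $\dot H^1$. For large $j$, the smooth obstacle $\R^3\setminus G_j\supset K$ thus satisfies \eqref{pregain} with $8\delta$ in place of $7\delta$. Choosing $8\delta\le\epsilon$ proves Theorem \ref{thm:obstacle}. \qed

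\section{Unbounded flows: proofs of Theorems \ref{thm:main} and \ref{thm:NS}}\label{sec:iter}

\subsection{Inserting one obstacle}
Let $G$ be a bounded domain, $\bU\in\cV(G)\cap H^2_{\rm loc}(G)$, and $y\in G$ with $\bU(y)\ne0$. Write $\bU(y)=\lambda Oe_3$, with $\lambda>0$ and $O$ a rotation. For a compact set $K\subset B_2$ and small $s>0$ put
\[
\Phi(x):=y+sOx,\qquad G':=G\setminus\Phi(K),\qquad\widetilde\bU:=\Pi_{G'}\bU .
\]

\begin{lemma}\label{lem:step}
For small $s$, and with constants independent of $K$ and $s$,
\begin{equation}\label{step1}
\|\nabla(\widetilde\bU-\bU)\|_2\le Cs^{\frac12},\qquad\|\widetilde\bU-\bU\|_3\le Cs^{\frac34}.
\end{equation}
Suppose that $\bU'\in\cV(G')$ satisfies
\begin{equation}\label{close}
\|\nabla(\bU'-\widetilde\bU)\|_2\le C's^{\frac34}.
\end{equation}
Then, for every ball $B\subset B_2$ of radius $2a$,
\begin{equation}\label{step2}
\int_{\Phi(B)}|\bU'|\,dx\ge s^3\Big(\lambda\int_B|\bU_K|\,dx-C(1+C')a^{\frac52}s^{\frac14}\Big).
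\end{equation}
\end{lemma}

\begin{proof}
Near $y$ the field $\bU$ belongs to $W^{1,6}\subset C^{0,1/2}$. The rescaled field $\lambda^{-1}O^{-1}\bU\circ\Phi$ is therefore within $Cs^{1/2}$ of $e_3$ in $H^1(B_4)$. The domain $\Phi^{-1}(G)$ contains a ball $B_R$ with $R=c/s$. We apply Lemma \ref{lem:transfer}(ii) and scale back, which multiplies $\dot H^1$-norms by $\lambda s^{1/2}$. The result is
\[
\widetilde\bU=\bU-\lambda O\bW_K\circ\Phi^{-1}+\bZ,\qquad\|\nabla\bZ\|_2\le Cs .
\]
Now \eqref{step1} follows from Lemma \ref{lem:transfer}(i), because $G$ is bounded and $\|\bW_K\circ\Phi^{-1}\|_4\le Cs^{3/4}$. Next,
\[
\bU'=\lambda O\bU_K\circ\Phi^{-1}+(\bU-\bU(y))+\bZ',\qquad\|\bZ'\|_6\le C(1+C')s^{\frac34}.
\]
The integrals over $\Phi(B)$ of the moduli of the last two terms are at most $Cs^{1/2}(as)^3$ and $C(1+C')s^{3/4}(as)^{5/2}$. This proves \eqref{step2}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:Xie}}
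We construct domains $\Omega_k$, with Stokes velocities $\bU_k$, and points $x_k\in\Omega_k$ with $\bU_k(x_k)\ne0$. The construction starts from the given $\Omega_0$ and $x_0$. Let $\sB_{-1}$ be a ball around $x_0$ inside the prescribed neighborhood.

\emph{Step 1: the induction.} Suppose that $\Omega_k$, $\sB_{k-1}$ and $x_k\in\Omega_k\cap\sB_{k-1}$ have been chosen. Take $K$, $B$ and $a$ from Theorem \ref{thm:obstacle} with $\epsilon=\epsilon_k:=1/(k+1)$. Apply Lemma \ref{lem:step} with $G=\Omega_k$, $\bU=\bU_k$, $y=x_k$ and $s=s_k:=a^{8\epsilon}$. Put
\[
K_k:=\Phi(K),\qquad\sB_k:=\Phi(B),\qquad\Omega_{k+1}:=\Omega_k\setminus K_k .
\]
Then $\bU_{k+1}=\widetilde\bU$, so \eqref{close} holds with $\bU'=\bU_{k+1}$. The radius of $\sB_k$ is $t_k=2a^{1+8\epsilon}$. The constants in Lemma \ref{lem:step} do not depend on $K$. Hence, for small $a$, \eqref{gain} and \eqref{step2} give
\begin{equation}\label{stage}
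\int_{\sB_k}|\bU_{k+1}|\,dx\ge a^{\frac52+25\epsilon}(\lambda-Ca^\epsilon)\ge2t_k^{\frac52+6\epsilon_k}.
\end{equation}
By \eqref{step1} we can take $a$ so small that, in addition,
\begin{gather}
B(x_k,8s_k)\subset\Omega_k\cap\sB_{k-1},\qquad\|\nabla(\bU_{k+1}-\bU_k)\|_2\le2^{-k},\label{ind1}\\
\int_{\sB_j}|\bU_{k+1}-\bU_k|\,dx\le2^{-k-1}\int_{\sB_j}|\bU_{j+1}|\,dx\qquad(0\le j<k).\label{ind2}
\end{gather}
The set $\Omega_{k+1}$ is connected, since $K$ has connected complement. The field $\bU_{k+1}$ vanishes outside $\Omega_{k+1}$, so we can choose $x_{k+1}\in\Omega_{k+1}\cap\sB_k$ with
\begin{equation}\label{next}
|\bU_{k+1}(x_{k+1})|\ge\fint_{\sB_k}|\bU_{k+1}|\,dx>0 .
\end{equation}

\emph{Step 2: the limit.} We have $K_k\cup\sB_k\subset B(x_k,2s_k)$. By \eqref{ind1}, the balls $\overline B(x_k,2s_k)$ are nested and shrink to a point $x_*$, which belongs to every $\sB_k$. Also $t_{k+1}\le t_k/4$. The set \eqref{Omega} is the increasing union of the domains $\Omega_k\setminus\overline B(x_k,2s_k)$, so it is a domain. We claim that
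\begin{equation}\label{inter}
\bigcap_k\cV(\Omega_k)=\cV(\Omega).
\end{equation}
One inclusion is clear. If $\bV$ belongs to the left-hand side, then $\bV-T_{x_k,s_k}\bV\in\cV(\Omega)$ by \eqref{T2}. By \eqref{T1} and H\"older's inequality,
\[
\|\nabla T_{x_k,s_k}\bV\|_2\le C\big(\|\nabla\bV\|_{L^2(B(x_k,4s_k))}+\|\bV\|_{L^6(B(x_k,4s_k))}\big)\to0 .
\]
This proves \eqref{inter}.

By \eqref{ind1} and \eqref{inter}, $\bU_k$ converges in $\dot H^1$ to a field $\bU\in\cV(\Omega)$. Test fields in $\Omega$ are admissible in every $\Omega_k$, so $\bU$ is the Stokes velocity in $\Omega$. From \eqref{ind2} and \eqref{stage} we obtain
\begin{equation}\label{final}
\int_{B(x_*,2t_k)}|\bU|\,dx\ge\int_{\sB_k}|\bU|\,dx\ge\frac12\int_{\sB_k}|\bU_{k+1}|\,dx\ge t_k^{\frac52+6\epsilon_k}.
\end{equation}
Since $\epsilon_k\to0$, this proves \eqref{blow}.

If $\bU$ were in $L^q$, its mean modulus on $B(x_*,t)$ would be $O(t^{-3/q})$. If $\int|\bU|^2|x-x_*|^{-\sigma}dx$ were finite, this mean would be $O(t^{(\sigma-3)/2})$. By \eqref{blow}, the first is impossible for $q>6$, and the second for $\sigma>2$.

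Finally, $\overline B(x_*,2t_k)\setminus\Omega$ contains a flat annulus with radii $t_k/2$ and $t_k$. Its capacity is $ct_k$, with $c$ absolute. Each of the disjoint intervals $(2t_k,4t_k)$ thus contributes a fixed amount to the integral in \eqref{Wiener}. This completes the proof of Theorem \ref{thm:main}. \qed

\medskip
To prove Corollary \ref{cor:Xie}, take $\Omega_0=B_1$ and a force with nonzero Stokes velocity. On $\Omega$, with $y=x_*$, the left-hand sides of \eqref{GN} and \eqref{CKN} are infinite and the right-hand sides are finite. The domains $\Omega_k$ are smooth, and
\[
\|\nabla\bU_k\|_2\le\|\nabla\bU_0\|_2,\qquad\|A_{\Omega_k}\bU_k\|_2\le\|\bF\|_2 .
\]
By Fatou's lemma, the left-hand sides for $\bU_k$ tend to infinity. \qed

\begin{remark}
In a rough domain, $\cV(\Omega)$ can be smaller than the space of all solenoidal fields in $H^1_0(\Omega)^3$. This plays no role here. If $\Omega_0$ is smooth, the two spaces coincide for our domain, by (H) and \eqref{inter}.
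\end{remark}

\subsection{Proof of Theorem \ref{thm:NS}}
We repeat the construction with other fields $\bU_k\in\cV(\Omega_k)\cap H^2_{\rm loc}(\Omega_k)$. Step 1 used only the estimate \eqref{close} for $\bU'=\bU_{k+1}$ and $\widetilde\bU=\Pi_{\Omega_{k+1}}\bU_k$, with $C'$ independent of $K$ and $s$. So it suffices to check this estimate and to identify the limit.

(i) Choose $c_0$ such that $\|\bV\|_3\le c_0\|\nabla\bV\|_2$ and $\|\bV\|_6\le c_0\|\nabla\bV\|_2$ on $\cV(\Omega_0)$. In each subdomain $G$ of $\Omega_0$, the steady Navier--Stokes equations have a weak solution $\bU\in\cV(G)\cap H^2_{\rm loc}(G)$, that is,
\[
\langle\bU,\bV\rangle=\int\bF\cdot\bV\,dx+\int(\bU\otimes\bU):\nabla\bV\,dx\qquad(\bV\in\cV(G));
\]
see \cite[Chapter IX]{Gal11}. Every weak solution satisfies $\|\nabla\bU\|_2\le C(\Omega_0)\|\bF\|_2$. We take $\bF$ so small that this bound is at most $1/(4c_0^2)$. The solution is then unique. Let $\bU_k$ be the solution in $\Omega_k$.

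For $\bV\in\cV(\Omega_{k+1})$,
\[
\langle\bU_{k+1}-\widetilde\bU,\bV\rangle=\int(\bU_{k+1}\otimes\bU_{k+1}-\bU_k\otimes\bU_k):\nabla\bV\,dx .
\]
Therefore
\begin{align*}
\|\nabla(\bU_{k+1}-\widetilde\bU)\|_2&\le(\|\bU_k\|_6+\|\bU_{k+1}\|_6)\|\bU_{k+1}-\bU_k\|_3\\
&\le\frac12\|\nabla(\bU_{k+1}-\widetilde\bU)\|_2+\frac1{2c_0}\|\widetilde\bU-\bU_k\|_3 ,
\end{align*}
and \eqref{close} follows from \eqref{step1}. The convergence $\bU_k\to\bU$ in $\dot H^1$ is strong, so $\bU$ is the weak solution in $\Omega$.

(ii) Let $\Gamma_k$ be the operator on $L^2(\Omega_0)^3$ sending a force to its Stokes velocity in $\Omega_k$. It is compact, self-adjoint and nonnegative. Its largest eigenvalue is $1/\Lambda_k$, where $\Lambda_k$ is the first Stokes eigenvalue of $\Omega_k$. Suppose by induction that this eigenvalue is simple, and let $\bU_k$ be an eigenfunction with $\|\bU_k\|_2=1$. We start at any point $x_0$ where $\bU_0\ne0$.

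Since $\Gamma_{k+1}=\Pi_{\Omega_{k+1}}\Gamma_k$, the estimates \eqref{T1}, \eqref{T2} and the interior $H^2$-estimate give
\[
\int\bF\cdot(\Gamma_k-\Gamma_{k+1})\bF\,dx=\|\nabla(I-\Pi_{\Omega_{k+1}})\Gamma_k\bF\|_2^2\le\|\nabla T_{x_k,s}\Gamma_k\bF\|_2^2\le Cs\|\bF\|_2^2 .
\]
Here $C$ is independent of $K$, $s$ and $\bF$. Thus $\|\Gamma_k-\Gamma_{k+1}\|\le Cs$. For small $s$ the first eigenvalue remains simple, and a suitable normalized eigenfunction satisfies $\|\Lambda_{k+1}\bU_{k+1}-\Lambda_k\bU_k\|_2\le Cs$. Then
\[
\bU_{k+1}-\widetilde\bU=\Gamma_{k+1}(\Lambda_{k+1}\bU_{k+1}-\Lambda_k\bU_k)
\]
has $\dot H^1$-norm at most $Cs$, which gives \eqref{close}.

The limit $\bU\in\cV(\Omega)$ has $\|\bU\|_2=1$ and $\|\nabla\bU\|_2^2=\lim\Lambda_k$. Each $\Lambda_k$ is at most the first eigenvalue of $\Omega$. Hence $\bU$ is a first eigenfunction of $\Omega$. \qed

\section{The Lam\'e system: proof of Theorem \ref{thm:Lame}}\label{sec:Lame}

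Fix $K$ and $B$ from Theorem \ref{thm:obstacle}, with $\epsilon=\frac14$ and with $a$ so small that $\fint_B|\bU_K|\ge3$. For $\alpha>0$ let $\bW^\alpha_K$ minimize
\[
\|\nabla\bW\|_2^2+\alpha\|\dv\bW\|_2^2
\]
over $\bE+\dot H^1_0(\R^3\setminus K)^3$, and put $\bU_K^\alpha:=e_3-\bW_K^\alpha$.

The minimum is at most $\|\nabla\bW_K\|_2^2$. As $\alpha\to\infty$, every weak limit of $\bW_K^\alpha$ is therefore solenoidal, and has norm at most $\|\nabla\bW_K\|_2$. By (H) it lies in $\bE+\cV(\R^3\setminus K)$, so it equals $\bW_K$. The norms converge as well, hence $\bW^\alpha_K\to\bW_K$ strongly in $\dot H^1$. We choose $\alpha_0$ so that
\begin{equation}\label{Lgain}
\fint_B|\bU_K^\alpha|\,dx>2\qquad\text{for all }\alpha\ge\alpha_0 .
\end{equation}

Now fix $\alpha\ge\alpha_0$. Replace $\cV(G)$ by $\dot H^1_0(G)^3$, with the scalar product $\langle\bU,\bV\rangle+\alpha\int\dv\bU\dv\bV$. Replace $T$ by multiplication by $\chi$, and the Oseen tensor by the Kelvin matrix, which is also homogeneous of degree $-1$. The use of $\chi e_3$ instead of $\bE$ does not change $\bW_K^\alpha$, since the two fields agree near $K$. The Lam\'e system is invariant under rotations, and its solutions with force in $L^2$ belong to $H^2_{\rm loc}$. The proofs of Lemmas \ref{lem:transfer} and \ref{lem:step} and of \eqref{inter} then apply without further change, with constants depending on $\alpha$.

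We run the induction of Section \ref{sec:iter} with the same $K$ and $B$ at every stage, now choosing $s_k$ freely. By \eqref{step2} and \eqref{Lgain}, a sufficiently small $s_k$ gives \eqref{ind1}, \eqref{ind2} and
\[
\fint_{\sB_k}|\bU_{k+1}|\,dx\ge2|\bU_k(x_k)| .
\]
With the choice \eqref{next} of $x_{k+1}$, this mean is at least $2^{k+1}|\bU_0(x_0)|$. As in \eqref{final}, the solution $\bU$ in the limit domain satisfies
\[
\fint_{\sB_k}|\bU|\,dx\ge2^k|\bU_0(x_0)| .
\]
The balls $\sB_k$ shrink to $x_*$, so $\bU$ is unbounded near $x_*$. Condition \eqref{Wiener} follows from the annuli exactly as before. \qed

\end{document}
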